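\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ot}{\otimes}
\DeclareMathOperator{\FPdim}{FPdim}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Modular categories with a generator of dimension $d$]
{Finiteness of unitary modular categories generated by an object of given
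dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an analogue of Jordan's theorem for unitary modular categories: if
such a category is generated by an object of dimension $d$, then the dimension
of its adjoint subcategory is bounded in terms of $d$. In particular, only
finitely many simple unitary modular categories have a simple object of a given
dimension $d>1$. We also show that every object of a unitary braided tensor
category, even one with infinitely many simple objects, has the same dimension
as an object of a unitary modular category. These dimensions form a closed,
well-ordered set of order type $\omega^\omega$, and we describe its limit points.
\end{abstract}

\maketitle

\section{Introduction}

Modular categories are usually sorted by a global measure of size. There are
finitely many of each Frobenius-Perron dimension \cite{ENO1} and finitely many
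of each rank \cite{BNRW}. The integral ones have been studied in detail when
the rank is small or the dimension has few prime factors. In dimensions $pq^4$
and $p^2q^2$, Bruillard et al.\ \cite{B} use the short list of possible
dimensions of simple objects to find Tannakian subcategories. They arrive at
group-theoretical categories, with exceptions related to Tambara-Yamagami
categories and to a quantum group. (See \cite{ABPP} for a gap in the case
$p^2q^2$, and for ranks up to $13$.)

Much less is known if only the dimension $d$ of one object is prescribed. The
values $d<2$ are given by Jones' theorem \cite{J}, and the corresponding
categories are studied in \cite{FK,EM}. Values slightly above $2$ are restricted
in \cite{L,R} for unitary braided categories and in \cite{CMS} for fusion
categories. For general $d$ we know of no earlier finiteness theorem. Nor, to
our knowledge, was it known whether the dimensions in unitary braided
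categories with infinitely many simple objects form a countable set. These
include the statistical dimensions of low-dimensional quantum field theory
\cite{FRS}. Without a unitary braiding, every real number $d\geq 2$ occurs.

We answer both questions. A fusion category is called \emph{simple} if it has no
proper nontrivial fusion subcategory.

\begin{theorem}\label{main1}
For each real number $d\geq 1$ there is a constant $J(d)$ with the following
properties.
\begin{enumerate}
\item If a unitary modular category $\C$ is generated by an object of dimension
$d$, then $\FPdim(\C_{ad})\leq J(d)$. Hence there are finitely many
possibilities for $\C_{ad}$. If $d>1$, only finitely many simple unitary modular
categories have a simple object of dimension $d$.
\item If $\C$ is moreover integral, then $\C\cong\C_0\boxtimes\PP$, where $\PP$
is pointed and all prime factors of $\FPdim(\C_0)$ are at most $J(d)$.
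\end{enumerate}
\end{theorem}

Integral modular categories of dimension $p^aq^b$ are unitary as braided
categories \cite{ENO2,GHR,G}, so the theorem applies to all of them. Pointed
categories show that $\C_{ad}$ cannot be replaced by $\C$. The quantum group
categories of $\mathfrak{sl}_2$ show that ``dimension $d$'' cannot be replaced
by ``dimension at most $d$''. Lie algebras are always behind this second
phenomenon: in Theorem \ref{lie} we show that all but finitely many simple
examples with a generator of dimension at most $d$ resemble the representation
category of a simple Lie algebra, to any prescribed depth.

\begin{theorem}\label{main2}
Let $\DD$ be the set of dimensions of nonzero objects in unitary braided
categories, with no restriction on the number of simple objects.
\begin{enumerate}
\item Every element of $\DD$ is the dimension of an object of a unitary modular
category. In particular, it is a cyclotomic integer.
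\item The set $\DD$ is closed in $\mathbb R$ and well ordered, of order type
$\omega^\omega$. Its limit points are exactly the numbers $2a+b$ with $a\in\DD$
and $b\in\DD\cup\{0\}$.
\end{enumerate}
\end{theorem}

Both results rest on a structure theorem (Theorem \ref{bound}). Once the
Tannakian part of the M\"uger center is removed, a finitely generated unitary
braided category has a \emph{finite} adjoint subcategory, with an explicit bound
on its dimension.

Several ideas are borrowed. We measure how far an object is from being
transparent by an operator norm, in the spirit of the Bieberbach-Frobenius proof
of Jordan's theorem. Lemma \ref{growth} is a quantitative form of the theorem of
Longo and Roberts \cite{LR} that unitary braided categories are amenable, and
it uses a braid identity that also appears in \cite{EP}. The infinitesimal
braidings of Section \ref{sec4} go back to Drinfeld \cite{D}. For fusion
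categories, the absence of decreasing sequences of dimensions can also be
approached through the arithmetic of cyclotomic integers (compare
\cite{Lo,CMS}). That approach does not reach infinite categories and does not
bound the number of categories.

\section{Some standard results}

We collect here the facts that will be needed; see \cite{EGNO,LR,M1,NT}.

A {\bf unitary braided category} is a rigid $C^*$-tensor category with simple
unit $\one$, direct sums and subobjects, equipped with a unitary braiding $c$.
It is semisimple with finite-dimensional morphism spaces, but the set
$\Irr(\C)$ of classes of simple objects may be infinite. We write $\tr$ for the
canonical positive spherical trace, $d(U)=\tr(\id_U)$, and $\tau=\tr/d(U)$ on
$\End(U)$. We put $\dim\C=\sum_{Z\in\Irr(\C)}d(Z)^2$. In a fusion category these
are the Frobenius-Perron dimensions. An object $X$ {\bf generates} $\C$ if every
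simple object occurs in a tensor product of copies of $X$ and $X^*$.

The {\bf adjoint subcategory} $\C_{ad}$ is generated by the objects $Z\ot Z^*$
with $Z$ simple. It is the trivial component of the universal grading of $\C$,
whose group we denote by $\Gamma(\C)$. Two simple objects $Z,Z'$ have the same
degree if and only if $Z'$ occurs in $Z\ot A$ for some $A\in\C_{ad}$.

The {\bf monodromy} of two objects is $M_{U,U'}=c_{U',U}c_{U,U'}$. It satisfies
\begin{equation}\label{hex}
M_{U,U'\ot U''}=(c_{U',U}\ot\id)(\id\ot M_{U,U''})(c_{U',U}^{-1}\ot\id)
(M_{U,U'}\ot\id).
\end{equation}
The objects {\bf centralize} each other if $M_{U,U'}=1$, and $U$ is
{\bf transparent} if it centralizes every object. It is enough to check this on
a generator. Put
\[
\ell(U,U')=\|M_{U,U'}-1\|,\qquad s(U,U')=\tau(M_{U,U'}).
\]
Both functions are symmetric. The function $\ell$ does not increase on passing
to subobjects, and by \eqref{hex} it is subadditive on tensor products. We have
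$|s(U,U')|\leq1$, with equality if and only if $M_{U,U'}$ is a scalar, and
$s(U^*,U')=\overline{s(U,U')}$. For simple $Z$, the map $U\mapsto d(U)s(U,Z)$ is
a character of the Grothendieck ring. The monodromy with an invertible object
defines a character of $\Gamma(\C)$, so invertible objects centralize $\C_{ad}$.

The right partial trace of $c_{U,U}$ is a unitary $\theta_U$, the {\bf twist},
and $\theta_{U\ot U'}=M_{U,U'}(\theta_U\ot\theta_{U'})$. Transparent simple
objects have twist $\pm1$. We call $\C$ {\bf reduced} if $\one$ is the only
transparent simple object with twist $1$. Modular categories are reduced.

\begin{lemma}\label{ferm}
If $Z$ is simple, then every transparent simple summand of $Z\ot Z^*$ has twist
$1$. A reduced category has at most one transparent simple object other than
$\one$, and this object is invertible.
\end{lemma}

\begin{proof}
If $W$ is such a summand, then $Z$ occurs in $W\ot Z$, whose twist is the scalar
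$\theta_W\theta_Z$. If $f,f'$ are transparent simple objects with twist $-1$ in
a reduced category, then $f^*\ot f'$ is a multiple of $\one$. So $f\cong f'$ is
invertible.
\end{proof}

\begin{theorem}[\cite{DR,M1}]\label{deeq}
Let $\C$ be a unitary braided category generated by one object, and let $\T$ be
the subcategory of transparent objects with twist $1$. Then $\T\cong\Rep(G)$ as
symmetric categories, for a compact group $G$. There are a unitary braided
category $\D$ and a trace-preserving unitary braided functor $F:\C\to\D$ such
that:
\begin{enumerate}
\item Every object of $\D$ is a summand of some $FU$.
\item The group $G$ acts continuously on the spaces $H(U,U')=\Hom_\D(FU,FU')$,
compatibly with composition, tensor products and adjoints. The fixed points are
$\Hom_\C(U,U')$.
\item As an object of $\Rep(G)=\T$, the space $H(U,U')$ is the largest subobject
of $U'\ot U^*$ that lies in $\T$.
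\end{enumerate}
\end{theorem}

We call the de-equivariantization $\D$ the {\bf reduction} of $\C$. By (3), $F$
sends the objects of $\T$ to multiples of $\one$. If $U$ is simple and $Y$ is a
simple summand of $FU$, then $\theta_Y=\theta_U$ and $s(Y,FU')=s(U,U')$ for all
$U'$. It follows that $\D$ is reduced.

\begin{theorem}[\cite{ENO1}]\label{eno}
Up to equivalence, there are finitely many braided fusion categories whose
Frobenius-Perron dimension is below a given bound. The Frobenius-Perron dimension
of an object of a fusion category is a cyclotomic integer.
\end{theorem}

We also use Jordan's theorem: a finite subgroup of $GL_N(\mathbb C)$ has an
abelian subgroup of index bounded in terms of $N$. The degrees of its
irreducible representations are therefore bounded in terms of $N$.

\section{Finitely generated categories}

\begin{lemma}\label{growth}
Let $X\neq0$ be an object of dimension $d$ in a unitary braided category. Then
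$\dim\End(X^{\ot n})\geq d^{2n}(n+1)^{-d^2}$ for all $n\geq0$.
\end{lemma}

\begin{proof}
Let $A_n=\End(X^{\ot n})$, with inner product $\tau(a^*b)$, and let
$a_n=\dim A_n$. Embed $A_n$ in $A_{n+1}$ by $a\mapsto a\ot\id$. The normalized
partial trace $E:A_{n+1}\to A_n$ is an $A_n$-bimodule map preserving $\tau$. Let
$\sigma_j$ be the braiding of the factors $j$ and $j+1$. Put
$w_i=\sigma_i\sigma_{i+1}\cdots\sigma_n$ for $1\leq i\leq n$, and $w_{n+1}=1$.
The braid relations give $w_i^{-1}\sigma_m=\sigma_{m-1}w_i^{-1}$ for
$i<m\leq n$. Hence, for $i<j$,
\[
w_i^*w_j=(\sigma_{j-1}\cdots\sigma_{n-1})\,\sigma_n^{-1}\,
(\sigma_{n-1}^{-1}\cdots\sigma_i^{-1}).
\]
The two outer factors, which may be empty, lie in $A_n$, and
$E(\sigma_n^{-1})=d^{-1}(\id\ot\theta_X^{-1})$. So $E(w_i^*w_j)$ is $d^{-1}$
times a unitary whenever $i\neq j$.

Define $T:A_n^{\oplus(n+1)}\to A_{n+1}$ by $T((b_i))=\sum_iw_ib_i$. The $(i,j)$
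block of the positive operator $T^*T$ is left multiplication by $E(w_i^*w_j)$.
The Cauchy-Schwarz inequality, applied to its nonzero eigenvalues, gives
\[
a_{n+1}\geq\operatorname{rank}T\geq\frac{(\Tr T^*T)^2}{\Tr((T^*T)^2)}
=\frac{(n+1)^2a_n^2}{(n+1)a_n(1+n/d^2)}=a_n\,d^2\,\frac{n+1}{n+d^2}.
\]
By Bernoulli's inequality, $\frac{n+d^2}{n+1}\leq(\frac{n+2}{n+1})^{d^2}$. The
lemma follows by induction from $a_0=1$.
\end{proof}

Let $\C$ be reduced and generated by $X=\bigoplus_iX_i$, with the $X_i$ simple,
and let $d=d(X)$. Define
\[
\delta(X)=\min\{\ell(X,W)\mid W\not\cong\one\text{ is a simple summand of some }
X_i^*\ot X_i\},
\]
and put $\delta(X)=2$ if there is no such $W$. By Lemma \ref{ferm} none of these
$W$ is transparent, so $0<\delta(X)\leq2$.

\begin{lemma}\label{gap}
Let $\eta=\delta(X)^2/(8d^2)$. Every simple object $Z$ with $|s(X,Z)|>1-\eta$ is
invertible.
\end{lemma}

\begin{proof}
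If a simple object $Y$ occurs in $X\ot Z$, then $Z$ occurs in $X^*\ot Y$, so
$d(Y)\geq d(Z)/d$. Thus every nonzero projection $e\in\End(X\ot Z)$ has
$\tau(e)\geq d^{-2}$, and $\|a\|^2\leq d^2\tau(a^*a)$ for all $a$ in this
algebra. With $\lambda=s(X,Z)/|s(X,Z)|$ we obtain
\[
\|M_{X,Z}-\lambda\|^2\leq 2d^2(1-|s(X,Z)|)<\delta(X)^2/4.
\]
The same argument gives $\|M_{X,Z^*}-\bar\lambda\|<\delta(X)/2$. By \eqref{hex},
$\ell(X,Z\ot Z^*)<\delta(X)$.

Hence $\one$ is the only simple summand common to $Z\ot Z^*$ and
$X_i^*\ot X_i$. So $\End(X_i\ot Z)\cong\Hom(X_i^*\ot X_i,Z\ot Z^*)$ is
one-dimensional, and $M_{X_i,Z}$ is a scalar. Therefore
$s(X_i,Z\ot Z^*)=|s(X_i,Z)|^2=1$ for every $i$, that is, $Z\ot Z^*$ is
transparent. By Lemma \ref{ferm} it is a multiple of $\one$, so $Z$ is
invertible.
\end{proof}

\begin{theorem}\label{bound}
Let $\C$ be a reduced unitary braided category generated by an object $X$ of
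dimension $d$. Then $\C_{ad}$ is a fusion category, and
\[
\dim\C_{ad}\leq\bigl(7d^2/\delta(X)\bigr)^{4d^2}.
\]
The degrees of the invertible objects form a subgroup of finite index in
$\Gamma(\C)$.
\end{theorem}

\begin{proof}
Let $L=\one\oplus X\oplus X^*$. Define probability measures on $\Irr(\C)$ by
\[
\nu_k(Z)=\dim\Hom(Z,L^{\ot k})\,d(Z)/d(L)^k.
\]
For simple $U$ we have $\sum_Z\nu_k(Z)s(U,Z)=s(U,L)^k$. The number
$s(U,L)=(1+2d\operatorname{Re}s(U,X))/(1+2d)$ lies in $(-1,1]$, and it equals
$1$ exactly when $U$ is transparent. So for any object $U$, with largest
transparent subobject $U^{tr}$,
\begin{equation}\label{mean}
\lim_{k\to\infty}\sum_Z\nu_k(Z)\,d(U)s(U,Z)=d(U^{tr}).
\end{equation}

Take $U=(X\ot X^*)^{\ot n}$. The multiplicity of $\one$ in $U$ is
$\dim\End(X^{\ot n})$, so Lemma \ref{growth} gives
$\lim_k\sum_Z\nu_k(Z)|s(X,Z)|^{2n}\geq(n+1)^{-d^2}$. Let $I$ be the set of
invertible classes and $\kappa=\liminf_k\nu_k(I)$. By Lemma \ref{gap},
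\[
\kappa\geq(n+1)^{-d^2}-(1-\eta)^{2n}.
\]
Choose $n=N-1$, where $N=\lceil(2d^2/\eta)^2\rceil$. Then
$(1-\eta)^{2n}\leq e^{-\eta N}\leq e^{-2d^2\sqrt N}\leq\frac12N^{-d^2}$, and so
$\kappa\geq\frac12N^{-d^2}$.

Now let $S$ be a finite subset of $\Irr(\C_{ad})$. Put
$\Delta=\sum_{U\in S}d(U)^2$ and $\phi(Z)=\sum_{U\in S}d(U)^2s(U,Z)$. Then
$\phi=\Delta$ on $I$. By \eqref{mean} and Lemma \ref{ferm},
\[
\kappa\Delta^2\leq\lim_k\sum_Z\nu_k(Z)|\phi(Z)|^2
=\sum_{U,U'\in S}d(U)d(U')\,d\bigl((U^*\ot U')^{tr}\bigr)\leq2\Delta.
\]
Thus $\dim\C_{ad}\leq4N^{d^2}$. The stated bound follows, because
$4N\leq2048\,d^8/\delta(X)^4$ and $2048<7^4$.

Finally, let $A$ be the quotient of the abelian group $\Gamma(\C)$ by the
degrees of the invertible objects, and let $\mu$ be the image of $\nu_1$ on $A$.
The image of $\nu_k$ is the convolution power $\mu^{*k}$, so
$\nu_k(I)\leq\mu^{*k}(0)=\int_{\widehat A}\hat\mu^k$. The support of $\mu$
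contains $0$ and generates $A$, so $|\hat\mu|<1$ away from the trivial
character. If $A$ were infinite, the integral would tend to $0$, contradicting
$\kappa>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}(1)]
Let $X$ be an object of a unitary braided category. Passing to the reduction of
the subcategory that it generates, we may assume that $X$ generates a reduced
category $\C$. Write $\Gamma(\C)=\Gamma_0\oplus\mathbb Z^r$ with $\Gamma_0$
finite, and let $|Y|\in\mathbb Z^r$ be the second coordinate of the degree of a
simple object $Y$. By Theorem \ref{bound}, each graded component has finitely
many simple objects, and for some $N\geq1$ there are invertible objects
$g_1,\dots,g_r$ of degrees $Ne_1,\dots,Ne_r$.

Let $b_j$ be the character of $\Gamma(\C)$ given by the monodromy with $g_j$.
Both $b_j(e_k)^N$ and $b_k(e_j)^N$ equal the monodromy of $g_j$ and $g_k$.
Replace each $g_j$ by its power of exponent $N|\Gamma_0|$, and change $N$
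accordingly. Then $b_j$ is trivial on $\Gamma_0$, and
$b_j(e_k)=\exp(i\beta(e_j,e_k))$ for a real symmetric bilinear form $\beta$.

Multiplying $c_{Y,Y'}$ by the bicharacter $\exp(-i\beta(|Y|,|Y'|)/(2N))$ gives a
new unitary braiding. For this braiding each $g_j$ is transparent, so
$g_j^{\ot2}$ has twist $1$ and becomes trivial in the reduction. The objects
$g_j^{\ot2}$ generate a group with finitely many orbits on $\Irr(\C)$. Hence the
reduction is a unitary braided fusion category, and it has an object of
dimension $d(X)$. It embeds in its Drinfeld center, which is a unitary modular
category \cite{M2,G}. The last assertion follows from Theorem \ref{eno}.
\end{proof}

\section{Generators of bounded dimension}\label{sec4}

Throughout this section, $\C_n$ is a sequence of reduced unitary braided
categories, generated by nonzero objects $X_n$ of bounded dimension. Fix a
nonprincipal ultrafilter on $\mathbb N$. Limits, the symbols $O$ and $o$, and
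the words ``almost all $n$'' refer to this ultrafilter.

Consider the category whose objects are the sequences $U=(U_n)$, $U_n\in\C_n$,
of bounded dimension. Its morphisms are the norm-bounded sequences of morphisms,
modulo those whose norms tend to $0$. Since
$\dim\Hom(U_n,U_n')\leq d(U_n)d(U_n')$ is bounded, we have
$\dim\Hom(U,U')=\dim\Hom(U_n,U_n')$ for almost all $n$. The length of $U_n$ is
also bounded, so $U$ is a finite direct sum of sequences of simple objects, and
these are simple. In particular, $U\cong U'$ if and only if $U_n\cong U_n'$ for
almost all $n$. The braidings and the standard solutions of the conjugate
equations form bounded sequences. We thus obtain a unitary braided category in
which norms, traces and twists are the limits of those in the $\C_n$.

Let $\C$ be the subcategory generated by $X=(X_n)$, and let $G$ and $F:\C\to\D$
be as in Theorem \ref{deeq}. For a nonzero object $U$ of $\C$ put
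\[
r(U)=\bigl(d(U_n)/d(U)\bigr)_n .
\]
This is a positive element of the ultrapower of $\mathbb R$, an ordered field in
which positive elements have square roots. Thus $r(U)\leq1$ means that
$d(U_n)\leq d(U)$ for almost all $n$. We have $r(U^*)=r(U)$ and
$r(U\ot U')=r(U)r(U')$. The value of $r$ on a direct sum is the average of its
values on the summands, weighted by dimension. Our aim is to prove that
$r\leq1$.

\begin{lemma}\label{conn}
The group $G$ is connected.
\end{lemma}

\begin{proof}
Otherwise $G$ has a nontrivial finite quotient, and $\Rep(G)$ has a nontrivial
fusion subcategory. For almost all $n$, the $n$th terms of its simple objects
are the simple objects of a fusion subcategory $\E_n\subseteq\C_n$. Let $Y$ be a
simple summand of $X$, and consider the character $\chi(V)=d(V)s(V,Y_n)$ of the
Grothendieck ring of $\E_n$. The element $R=\sum_{V\in\Irr(\E_n)}d(V)V$
satisfies $VR=d(V)R$. Each $s(V,Y_n)$ tends to $1$, so $\chi(R)\neq0$ for almost
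all $n$, and then $\chi(V)=d(V)$ for all $V$. Hence $\E_n$ centralizes $X_n$,
and is transparent. Its twists are $\pm1$ and tend to $1$, so they equal $1$ for
almost all $n$. This is impossible, since $\C_n$ is reduced.
\end{proof}

\begin{proposition}\label{simple}
Let $K$ be a quotient of $G$ that is a simple compact Lie group of adjoint type,
and let $U$ be a nontrivial irreducible representation of $K$. Then
$r(U)\leq1$. If the $\C_n$ are fusion categories, then $r(U)<1$.
\end{proposition}

\begin{proof}
Let $\g$ be the complexified Lie algebra of $K$. The adjoint representation $V$
is self-dual and generates $\Rep(K)\subseteq\C$. Put $h_n=\ell(V_n,V_n)$, so
that $h_n\to0$.

{\bf Case (i):} $h_n=0$ for almost all $n$. Then $V_n$ generates a symmetric
category. By \cite{DR} it is, as a tensor category, the representation category
of a compact group $K_n$. Its dimensions are integers, so $r(U)=1$. If the
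$\C_n$ were fusion categories, the $K_n$ would be finite groups with faithful
representations of dimension $\dim\g$. Jordan's theorem would then bound the
dimensions of all irreducible representations of $K$, which is absurd.

{\bf Case (ii):} $h_n>0$ for almost all $n$. For $W,W'\in\Rep(K)$, subadditivity
gives $\ell(W_n,W_n')=O(h_n)$. So the sequence $(M_{W_n,W_n'}-1)/(ih_n)$ defines
a self-adjoint endomorphism $t_{W,W'}$ of $W\ot W'$. These endomorphisms are
natural in both variables, are compatible with the flip, and satisfy
$\|t_{V,V}\|=1$. By \eqref{hex}, $t_{W,W'\ot W''}=t_{12}+t_{13}$.

By Tannaka duality, a natural family of linear operators on the representations
of $K$ that obeys the Leibniz rule is the action of an element of $\g$. Applying
this in each variable, we see that $t$ is the action of an element of
$\g\ot\g$, which must be $K$-invariant. Hence
\[
t=\varepsilon\sum_ax_a\ot x_a,\qquad\varepsilon\in\mathbb R\setminus\{0\},
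\]
where $(x_a)$ is a basis of $i\operatorname{Lie}(K)$ that is orthonormal for the
Killing form. Put $Q(W)=\Tr_W(\sum_ax_a^2)$.

Let $W$ be irreducible. Using the principal logarithm, write
$M_{W_n,W_n}=\exp(ih_nt_n)$, so that $(t_n)$ represents $t=t_{W,W}$. Then
$P_n=c_{W_n,W_n}\exp(-ih_nt_n/2)$ is a self-adjoint unitary commuting with
$t_n$, and $(P_n)$ represents the flip $P$ of $W\ot W$. Thus
\begin{align*}
\operatorname{Re}\tr(c_{W_n,W_n})&=\tr(P_n)-\tfrac18h_n^2\Tr(Pt^2)+o(h_n^2),\\
\operatorname{Im}\tr(c_{W_n,W_n})&=\tfrac12h_n\Tr(Pt)+o(h_n).
\end{align*}
Since $\tr(c_{W_n,W_n})=\theta_{W_n}d(W_n)$ and $\tr(P_n)\to\dim W$, taking
absolute values gives
\[
d(W_n)=\tr(P_n)+\frac{h_n^2}{8}\left(\frac{\Tr(Pt)^2}{\dim W}-\Tr(Pt^2)\right)
+o(h_n^2).
\]
Let $C$ be the scalar by which $\sum_ax_a^2$ acts on $W$. For $y\in\g$ we have
$\sum_a[x_a,[x_a,y]]=y$, so $\sum_ax_ayx_a=(C-\frac12)y$ on $W$. Therefore
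\[
\Tr(Pt)=\varepsilon C\dim W,\qquad
\Tr(Pt^2)=\varepsilon^2\sum_{a,b}\Tr_W(x_ax_bx_ax_b)
=\varepsilon^2(C-\tfrac12)C\dim W.
\]

Let $R(K)$ be the complexified representation ring, and extend $Q$ and
$d_n(W)=d(W_n)$ linearly to it. The eigenobjects of $P_n$ represent $S^2W$ and
$\Lambda^2W$. So $\tr(P_n)=d_n(\psi W)$, where $\psi W=S^2W-\Lambda^2W$ is the
second Adams operation. We have shown that
\begin{equation}\label{adams}
d_n(\psi y)-d_n(y)=-\tfrac1{16}\varepsilon^2h_n^2Q(y)+o(h_n^2),
\qquad y\in R(K).
\end{equation}

It remains to solve \eqref{adams} for $d_n$. Call a linear form $\partial$ on
$R(K)$ a derivation if $\partial(yz)=\partial(y)\dim z+\partial(z)\dim y$. The
form $Q$ is a derivation, since the $x_a$ are traceless. Also $Q\psi=4Q$, since
$Q$ is a sum of second derivatives of the character at the identity. We claim
that a derivation with $\partial\psi=\partial$ is zero. Indeed, $R(K)$ is the
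ring of Weyl-invariant regular functions on a complex maximal torus. Through the
exponential map, its completion at the augmentation ideal $\mathfrak m$ is the
ring of Weyl-invariant power series on a Cartan subalgebra. There $\psi$ acts by
doubling the argument. So the eigenvalues of $\psi$ on
$\mathfrak m/\mathfrak m^2$ have the form $2^k$ with $k\geq1$, which proves the
claim.

Choose algebra generators $y_1,\dots,y_m$ of $R(K)$, and put
$\zeta_n=h_n^2+\sum_j|d_n(y_j)-\dim y_j|$. Every $y$ is a polynomial in the
$y_j$, so $\partial(y)=\lim\,(d_n(y)-\dim y)/\zeta_n$ is finite, and $\partial$
is a derivation. Let $\gamma=\lim h_n^2/\zeta_n$. By \eqref{adams}, the
derivation $\partial+\gamma\varepsilon^2Q/48$ is fixed by $\psi$. Hence
$\partial=-\gamma\varepsilon^2Q/48$. Since $\gamma+\sum_j|\partial(y_j)|=1$, we
must have $\gamma>0$. Consequently
\begin{equation}\label{second}
d(U_n)=\dim U-\tfrac1{48}\varepsilon^2h_n^2Q(U)+o(h_n^2).
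\end{equation}
As $Q(U)>0$, this gives $r(U)<1$.
\end{proof}

\begin{remark}
For the quantum group categories of $\mathfrak{sl}_2$ at $q=e^{ix}$ one has
$|\varepsilon|h_n\sim8x$, and the adjoint representation has $Q=3$. Formula
\eqref{second} gives $3-4x^2+o(x^2)$, in agreement with the quantum dimension
$1+2\cos2x$.
\end{remark}

\begin{lemma}\label{repG}
Every nonzero $V\in\Rep(G)$ has $r(V)\leq1$. If the $\C_n$ are fusion categories
and the image of $G$ in $GL(V)$ is not abelian, then $r(V)<1$.
\end{lemma}

\begin{proof}
We may assume that $V$ is irreducible. By Lemma \ref{conn} and Schur's lemma,
$G$ acts on $V\ot V^*$ through a connected compact Lie group with trivial
center. Such a group is a product of simple groups of adjoint type, and its
irreducible representations are tensor products of irreducible representations
of the factors. Now apply Proposition \ref{simple} to
$r(V)^2=r(V\ot V^*)$, noting that $V\ot V^*$ is a nontrivial representation if
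$\dim V>1$.
\end{proof}

For $U\in\C$, let $V_U=H(U,U)$. This is a finite-dimensional $C^*$-algebra with
an action of $G$, and so also an object of $\C$. Since $G$ is connected, it
fixes the minimal central projections of $V_U$, which are therefore morphisms of
$\C$. Thus $U$ is a direct sum of {\bf isotypic} objects, meaning objects $U'$
with $FU'\cong Y^{\oplus m}$ for a simple $Y\in\D$. We call $Y$ the {\bf type}
of $U'$. In particular, simple objects are isotypic, and every simple object of
$\D$ occurs as a type.

\begin{proposition}\label{general}
Every simple object $U$ of $\C$ satisfies $r(U)^2\leq r(V_U)\leq1$.
\end{proposition}

\begin{proof}
We first show that, for isotypic $U$, the ratio $r(U)/\sqrt{r(V_U)}$ depends
only on the type $Y$ of $U$. Let $U,U',U''$ be isotypic of type $Y$. Then
$V_{U\oplus U'\oplus U''}$ is a full matrix algebra. Each $g\in G$ acts on it as
conjugation by a block diagonal unitary $(a,a',a'')$. The trace of $g$ on
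$H(U',U)$ is $\Tr(a)\overline{\Tr(a')}$, and similarly for the other blocks.
Writing $H=H(U',U)$ and comparing characters, we get isomorphisms of
$G$-modules
\[
V_U\ot V_{U'}\cong H\ot H^*,\qquad H(U'',U)\ot V_{U'}\cong H(U'',U')\ot H.
\]
The second also holds if $U''$ has another type, as both sides then vanish. By
Theorem \ref{deeq}(3), $\Hom_\C(U'',U\ot V)\cong(H(U'',U)\ot V)^G$ for
$V\in\Rep(G)$. Letting $U''$ run over the simple objects, we conclude that
$U\ot V_{U'}\cong U'\ot H$. Hence
\[
r(V_U)r(V_{U'})=r(H)^2,\qquad r(U)r(V_{U'})=r(U')r(H),
\]
and so $r(U)^2/r(V_U)=r(U')^2/r(V_{U'})$. We may therefore define
$\rho(Y)=r(U)/\sqrt{r(V_U)}$. Since $V_{U^*}\cong V_U$, we have
$\rho(Y^*)=\rho(Y)$.

Next let $U,U'$ be isotypic of types $Y,Y'$. Write
$U\ot U'=\bigoplus_ZU_Z$, where $Z$ runs over the distinct simple summands of
$Y\ot Y'$ and $U_Z$ is isotypic of type $Z$. The tensor product of morphisms
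gives a unital $G$-equivariant homomorphism from the full matrix algebra
$V_U\ot V_{U'}$ to $V_{U_Z}$. If $B$ is the commutant of its image, then
$V_{U_Z}\cong V_U\ot V_{U'}\ot B$ as $G$-modules. By Lemma \ref{repG},
$r(V_{U_Z})\leq r(V_U)r(V_{U'})$. Now $r(U)r(U')$ is a weighted average of the
numbers $r(U_Z)=\rho(Z)\sqrt{r(V_{U_Z})}$, so
\begin{equation}\label{sub}
\rho(Y)\rho(Y')\leq\max\{\rho(Z)\mid Z\text{ a simple summand of }Y\ot Y'\}.
\end{equation}

By Theorem \ref{bound}, the set $\Irr(\D_{ad})$ is finite. Apply \eqref{sub}
with $Y=Y'$ an element of this set at which $\rho$ is largest. It follows that
$\rho\leq1$ on $\Irr(\D_{ad})$. For an arbitrary simple $Y$, taking $Y'=Y^*$ in
\eqref{sub} then gives $\rho(Y)^2\leq1$. This is the first inequality of the
proposition, and the second is Lemma \ref{repG}.
\end{proof}

\begin{theorem}\label{dich}
For almost all $n$ we have $d(X_n)\leq d(X)$. Moreover, one of the following
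holds:
\begin{enumerate}
\item There is a constant $J$ such that $\dim(\C_n)_{ad}\leq J$ and
$d(X_n)=d(X)$ for almost all $n$.
\item The object $FX$ has a simple summand of multiplicity at least $2$, and $G$
has a quotient $K$ that is a simple compact Lie group of adjoint type with
$\dim K<d(X)^2$. If the $\C_n$ are fusion categories, then $d(X_n)<d(X)$ for
almost all $n$.
\end{enumerate}
\end{theorem}

\begin{proof}
The first assertion follows from Proposition \ref{general}.

{\bf Case (i):} $FU$ is simple for every simple summand $U$ of $X$. Then
$V_U=\one$. By Theorem \ref{deeq}(3) and Lemma \ref{ferm}, no simple summand
$W\not\cong\one$ of $U^*\ot U$ is transparent, so $\ell(X,W)>0$. Hence
$\lim\delta(X_n)>0$, and Theorem \ref{bound} bounds $\dim(\C_n)_{ad}$ for almost
all $n$. The numbers $d(U_n)^2=d(U_n\ot U_n^*)$ are bounded, so by Theorem
\ref{eno} they take finitely many values for these $n$. Thus $d(U_n)=d(U)$ for
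almost all $n$, and (1) holds.

{\bf Case (ii):} $FU\cong Y^{\oplus m}$ with $Y$ simple and $m\geq2$, for some
simple summand $U$ of $X$. Then $G$ acts on $V_U\cong M_m(\mathbb C)$ through a
closed connected subgroup of $PU(m)$, and it fixes only the scalars. A torus in
$PU(m)$ fixes a subalgebra of dimension at least $m$, so this subgroup is not
abelian. It therefore has a simple quotient $K$ of adjoint type, and
$\dim K<m^2\leq d(X)^2$. If the $\C_n$ are fusion categories, then $r(V_U)<1$ by
Lemma \ref{repG}. By Proposition \ref{general}, $r(U)<1$ and hence $r(X)<1$. So
(2) holds.
\end{proof}

\section{Generators of dimension $d$}

\begin{proof}[Proof of Theorem \ref{main1}]
(1) Suppose that no bound exists. Choose unitary modular categories $\C_n$,
generated by objects $X_n$ of dimension $d$, with $\dim(\C_n)_{ad}\geq n$. Then
$d(X_n)=d(X)$ for all $n$, so neither alternative of Theorem \ref{dich} can
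hold. This contradiction proves that $J(d)$ exists, and Theorem \ref{eno} leaves
finitely many possibilities for $\C_{ad}$. If $\C$ is simple and has a simple
object of dimension $d>1$, then this object generates $\C$, and $\C=\C_{ad}$.

(2) Let $\C_{pt}$ be the subcategory generated by the invertible objects. Its
centralizer is $\C_{ad}$, and $\dim\C=\dim\C_{pt}\cdot\dim\C_{ad}$ \cite{GN}.
Let $\PP$ be generated by the invertible objects whose order has no prime factor
$p\leq J(d)$. Suppose that a simple object $g\in\PP$ centralizes $\PP$.
Invertible objects of coprime orders centralize each other, so $g$ centralizes
$\C_{pt}$ and lies in $\C_{ad}$. Its order is then at most $J(d)$, so
$g\cong\one$. Thus $\PP$ is modular, and $\C\cong\C_0\boxtimes\PP$, where $\C_0$
is the centralizer of $\PP$ \cite{M3}. Finally, $\dim\C_0$ is the product of the
integers $\dim\C_{ad}$ and $\dim\C_{pt}/\dim\PP$, neither of which has a prime
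factor larger than $J(d)$.
\end{proof}

\begin{remark}
The proof of (1) works for all reduced unitary braided fusion categories. It
thus covers the slightly degenerate ones, as well as the reduction of any
unitary braided fusion category. The representation categories of the dihedral
groups show that one must pass to the reduction.
\end{remark}

When the dimension of the generator is only bounded, we have the following.

\begin{theorem}\label{lie}
Fix $d>1$ and $R\geq1$, and consider the simple unitary modular categories that
have a simple object with dimension in $(1,d]$. With finitely many exceptions,
each of them has a simple object $V$ such that, for some simple complex Lie
algebra $\g$ with $\dim\g<d^2$,
\[
\dim\Hom(\one,V^{\ot k})=\dim(\g^{\ot k})^{\g}\quad(k\leq R),
\qquad\dim\g-1/R<d(V)<\dim\g.
\]
\end{theorem}

\begin{proof}
Suppose that $\C_1,\C_2,\dots$ are pairwise inequivalent exceptions. Each is
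generated by an object $X_n$ of dimension at most $d$ and equals its adjoint
subcategory. By Theorem \ref{eno}, $\dim\C_n\to\infty$. So alternative (2) of
Theorem \ref{dich} holds. Let $(V_n)$ represent the adjoint representation of
the group $K$ found there. For almost all $n$ the object $V_n$ has the stated
properties, the upper bound on $d(V_n)$ coming from Proposition \ref{simple}.
This is a contradiction.
\end{proof}

\subsection{The set of dimensions}

\begin{proof}[Proof of Theorem \ref{main2}(2)]
Let $d_n\in\DD$ converge to $d$. Passing to reductions, we may write
$d_n=d(X_n)$, where $X_n$ generates a reduced category $\C_n$. In the notation
of Section \ref{sec4} we have $d=d(X)\in\DD$, so $\DD$ is closed. By Theorem
\ref{dich} the sequence is not strictly decreasing. Since $\DD$ is bounded
below, it is well ordered.

If $d_n\neq d$ for all $n$, then alternative (2) of Theorem \ref{dich} holds.
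So $FX\cong Y\oplus Y\oplus Y'$ with $Y\neq0$, and $d=2d(Y)+d(Y')$. Conversely,
Deligne products show that $\DD$ is closed under sums and products. It contains
$2\cos(\pi/k)$ for all $k\geq3$ \cite{W}. Hence $2a+b$ is the limit of the
increasing sequence $2\cos(\pi/k)a+b$ in $\DD$.

Write $\DD_0=\DD\cup\{0\}$, and let $A^{(k)}$ denote the $k$th derived set of
$A$. For closed sets $A,B\subseteq[0,\infty)$, the set $A+B$ is closed, with
derived set $(A^{(1)}+B)\cup(A+B^{(1)})$. We have just shown that
$\DD^{(1)}=2\DD+\DD_0$, where $2A=\{2a\mid a\in A\}$. Therefore
\[
\DD^{(k+1)}=\bigcup_{i+j=k}\bigl(2\DD^{(i)}+\DD_0^{(j)}\bigr).
\]
Since $\min\DD=1$, induction gives $\min\DD^{(k)}=2k$ for all $k\geq1$. So every
derived set $\DD^{(k)}$ is nonempty, while a bounded interval meets only
finitely many of them. A closed well-ordered set with these two properties has
order type $\omega^\omega$.
\end{proof}

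\begin{remark}
The superselection sectors with finite statistics of a conformal net, or of a
local quantum field theory in two dimensions, form a unitary braided category
\cite{FRS}. Their statistical dimensions therefore lie in $\DD$ and are
cyclotomic integers. No rationality assumption on the theory is needed.
\end{remark}

\subsection{Conclusions}

A unitary modular category with a generator of dimension $d$ is an extension, by
an abelian group, of one of finitely many braided fusion categories. If the
dimension of the generator varies in a bounded interval, the adjoint
subcategories can grow without bound only when a simple compact Lie group
appears in the limit.

Three points are left open. The bound of Theorem \ref{bound} is explicit, but our
proof does not compute $J(d)$. Unitarity is used throughout, and we do not know
whether Theorem \ref{main1} holds without it. Finally, Theorem \ref{lie}
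suggests that all but finitely many of the categories considered there come from
quantum groups at roots of unity, possibly after de-equivariantization. We have
proved this only at bounded depth and, in \eqref{second}, to second order in the
dimensions.

\end{document}
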